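\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qc}{\overline{\mathbb{Q}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

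\begin{document}

\title{Fano manifolds which are rational exactly at algebraic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective family of Fano manifolds $X_\tau$ over an open subset of $\bA^1_{\bQ}$ with the following property. If $\tau$ is an algebraic number, then $X_\tau$ is rational and contains a cylinder. If $\tau$ is transcendental, then $X_\tau$ is not retract rational and contains no cylinder. Thus, over $\Qc$, neither rationality nor the existence of a cylinder passes from all closed fibers of a smooth projective family to its geometric generic fiber. The main step is the construction of a system of quadratic forms over $\bC(t_1,\dots,t_7)$, depending polynomially on $\tau$, which has a nontrivial zero precisely when $\tau$ is algebraic.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

A {\it cylinder} in an algebraic variety $X$ is a nonempty open subset isomorphic to $Z\times\bA^1$ for some variety $Z$. Cylinders govern additive group actions on affine cones \cite{KPZ13}, and on Fano varieties their existence is closely related to rationality (see the survey \cite{CPPZ21}). For a variety fibered over a base, one looks for cylinders of the following kind:

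\begin{definition}
Let $f:X\to Y$ be a dominant morphism. A cylinder $Z\times\bA^1\subseteq X$ is {\it vertical} with respect to $f$ if the restriction of $f$ to it factors through $Z$.
\end{definition}

Vertical cylinders correspond to cylinders in the generic fiber \cite[Lemma 3]{DK18}. Using this, Dubouloz and Kishimoto \cite{DK18} proved that a del Pezzo fibration has one exactly when it has degree at least $5$ and a rational section. Sawahara \cite{Saw} treated the fibrations whose generic fiber is a minimal weak del Pezzo surface of Picard rank two, and found that only degree $8$ can occur. In these results the general closed fibers are rational and contain cylinders, and the obstruction on the generic fiber disappears after a finite base change. Over an uncountable algebraically closed field of characteristic zero, this last phenomenon is general; see \cite{DK19} for cylinders and \cite{dFF13} for rationality. The proofs use uncountability, which leads to the following problem:

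\begin{prob}\label{prob}
Let $\cX\to T$ be a smooth projective morphism of varieties over $\Qc$.
\begin{enumerate}
\item If every closed fiber is rational, is the geometric generic fiber rational, or at least stably rational?
\item If every closed fiber contains a cylinder, does the geometric generic fiber contain one?
\end{enumerate}
\end{prob}

The rational fibers are parametrized by a countable union of closed subsets of $T$, and so are the stably rational ones \cite{KT19, NS19}. Hassett, Pirutka and Tschinkel \cite{HPT18} showed that this union can be a dense proper subset of $T(\bC)$. Problem \ref{prob}(1) asks whether such a subset can contain all of $T(\Qc)$. There are reasons to expect that it cannot. The rational fibers in \cite{HPT18} come from Noether--Lefschetz loci, and the locus where the Picard rank jumps never contains all of $T(\Qc)$ \cite{And96, MP12}. Moreover, degeneration arguments for very general fibers can usually be run in mixed characteristic, and then they produce stably irrational fibers over $\Qc$ (see, e.g., \cite{CP16}).

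We answer both parts of Problem \ref{prob} in the negative. Our first result concerns rational points. We call a system of quadratic forms over a field {\it anisotropic} if it has no nontrivial common zero over that field.

\begin{theorem}\label{main(1)}
There exist an integer $\ell_0$ and quadratic forms $Q_1,\dots,Q_r$ in $N$ variables, with coefficients in $\bZ[\tau,t_1,\dots,t_7]$, such that:
\begin{enumerate}
\item For every $\tau\in\Qc$, the forms have a nontrivial common zero over $\Qc(t_1,\dots,t_7)$.
\item Let $\Omega$ be an algebraically closed field whose characteristic is zero or greater than $\ell_0$, and let $\tau\in\Omega$ be transcendental over the prime field. Then the system is anisotropic over $\Omega(t_1,\dots,t_7)$.
\end{enumerate}
\end{theorem}

From it we deduce the main result:

\begin{theorem}\label{main(2)}
There exist a nonempty open subset $T\subseteq\bA^1_{\bQ}$ and a smooth projective morphism $\cX\to T$ whose complex fibers $X_\tau$ are Fano manifolds of Picard rank two, each with a structure of Mori fiber space $X_\tau\to\bP^n$, such that the following are equivalent for $\tau\in T(\bC)$:
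\begin{enumerate}
\item $\tau$ is an algebraic number.
\item $X_\tau$ is rational.
\item $X_\tau$ is retract rational.
\item $X_\tau$ contains a vertical cylinder with respect to $X_\tau\to\bP^n$.
\item $X_\tau$ contains a cylinder.
\end{enumerate}
\end{theorem}

Stable rationality lies between (2) and (3). Hence we obtain:

\begin{cor}
There is a smooth projective family of Fano manifolds over a curve over $\Qc$ in which every closed fiber is rational and contains a cylinder, while the geometric generic fiber is not stably rational and contains no cylinder. In particular, no finite base change of the family admits a vertical cylinder.
\end{cor}

The new idea is in the proof of Theorem \ref{main(1)}. We consider intersections of two quadrics $Y(h)$, depending on a cross-ratio $h$. They are modeled on the torsors used in \cite{CSS87} for Ch\^atelet surfaces, with the binary norm form replaced by a $5$-fold Pfister form. An explicit cubic map carries rational points of $Y(h)$ to rational points of $Y(h')$ for certain pairs $(h,h')$, over a field which does not depend on the pair. The map can therefore be iterated any number of times. A monic equation for an algebraic integer prescribes such an iteration, and in this way equations of all degrees are captured by one variety.

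Several ingredients have antecedents. Describing countable sets by equations over function fields goes back to Denef \cite{Den78} and Kim--Roush \cite{KR92}, who use endomorphisms of elliptic curves. Our use of values of a Pfister form in place of positive functions is inspired by Pfister's work on sums of squares and by Kochen \cite{Koc69}. Pfister forms appear in degeneration arguments in \cite{Sch19}, and specialization of $R$-equivalence is used in \cite{Kol04, CP16}. The passage from cylinders to additive group actions is that of \cite{KPZ13}.

The article is organized as follows. In \S\ref{2} we collect facts on quadratic forms and two specialization lemmas. In \S\ref{3} we prove Theorem \ref{main(1)}. In \S\ref{4} we construct the family and prove Theorem \ref{main(2)}, treating algebraic and transcendental parameters separately.

\section{Preliminaries}\label{2}

\subsection{Systems of quadratic forms}\label{2-1}
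The following lemma is classical.

\begin{lemma}\label{aniso}
Let $Q_1,\dots,Q_r$ be an anisotropic system in $N$ variables over a field $F$. Then:
\begin{enumerate}
\item The system stays anisotropic over the function field of a curve with a smooth $F$-point, and over any purely transcendental extension of $F$.
\item Let $u\in F(\bP^1)^N$. If all $Q_j(u)$ are regular at an $F$-point of $\bP^1$, then so is $u$.
\item Let $m_1,m_2,\dots$ be distinct square-free monomials in variables $a_1,\dots,a_e$. Then the system $\sum_i m_iQ_j(u_i)$ $(1\le j\le r)$, in vector variables $u_i$, is anisotropic over $F(a_1,\dots,a_e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), expand a vector violating the assertion in a local parameter. Its leading coefficient is a nontrivial common zero over $F$. For (3), take a nontrivial polynomial solution and fix a monomial order. Let $n_i$ be the leading monomial of $u_i\neq0$. The monomials $m_in_i^2$ are pairwise distinct. If $m_in_i^2$ is the largest, the leading coefficient of $u_i$ is a nontrivial common zero over $F$.
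\end{proof}

We also use Pfister's theorem \cite[Chapter X, \S1]{Lam05}: over a field of characteristic different from $2$, the nonzero values of a form $\langle1,s_1\rangle\otimes\dots\otimes\langle1,s_n\rangle$ form a multiplicative group.

\begin{lemma}\label{linear}
Let $W\subseteq\bP^m_F$ be a smooth complete intersection of $\rho$ quadrics which contains a $\rho$-dimensional linear subspace $\Lambda$ defined over $F$. Then $W$ contains a cylinder $Z\times\bA^1$ with $Z$ open in an affine space over $F$.
\end{lemma}

\begin{proof}
Choose coordinates $(v,v')$ with $\Lambda=\{v'=0\}$. The equations become $B_j(v,v')+C_j(v')=0$ with $B_j$ bilinear. Since $W$ is smooth along $\Lambda$, the $\rho$ linear forms $B_j(v,\cdot)$ are independent for each $v\ne0$. Hence the variety of pairs $([v],v')$ with all $B_j(v,v')=0$ has the same dimension as the space of vectors $v'$. It follows that the $\rho\times(\rho+1)$ matrix of the forms $B_j(\cdot,v')$ has rank $\rho$ for general $v'$. Set one coordinate of $v'$ equal to $1$, and let $Z$ be the locus where a suitable maximal minor does not vanish. Over $Z$, the equations determine $\rho$ coordinates of $v$ and leave the last one free.
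\end{proof}

\subsection{Two specialization lemmas}\label{2-2}
Let $F_1,\dots,F_\rho$ be bihomogeneous forms of positive bidegrees on $\bP^n\times\bP^m$, with coefficients in $\bZ[\tau]$, where $1\le\rho<\min(n,m)$. Let $\tau\in\bC$ be transcendental, and assume that the forms define a smooth complex variety $X$ of codimension $\rho$. By the Lefschetz theorem (see \cite[\S7.1]{Laz04}), $X$ is connected and $\Pic(X)$ is freely generated by the two hyperplane classes.

For a prime $\ell$, let $\Omega_\ell$ be an algebraic closure of $\bF_\ell(\tau)$. We write $R_\ell$ for the quotient of the polynomial ring over $\Omega_\ell$ in the $n+m+2$ coordinates by the reductions of the $F_j$, and $X_{(\ell)}\subseteq\bP^n\times\bP^m$ for the corresponding scheme. Every finite extension $E$ of $\bQ(\tau)$ has a discrete valuation ring $\fo$ dominating $\bZ[\tau]_{(\ell)}$, and the residue field of $\fo$ embeds in $\Omega_\ell$.

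\begin{lemma}\label{Ga}
Assume that $\dim R_\ell=n+m+2-\rho$. If $X$ contains a cylinder, then $\Spec R_\ell$ admits a nontrivial $\bG_a$-action.
\end{lemma}

\begin{proof}
Let $R$ be the quotient of the polynomial ring over $\bC$ by the $F_j$. It is a complete intersection, and outside a subset of codimension at least two $\Spec R$ is a $\bG_m^2$-torsor over $X$ with trivial Picard group. Hence $R$ is normal and factorial.

Let $U=Z\times\bA^1$ be a cylinder. Shrinking $Z$, we may assume that $Z$ is affine and that the torsor is trivial over $U$. The preimage $U\times\bG_m^2$ is an affine open subset of $\Spec R$, so it equals $\Spec R[1/g]$ for some $g\in R$. The derivation $\partial$ along $\bA^1$ kills the unit $g$. Thus $g^i\partial$ is a nonzero locally nilpotent derivation of $R$ for large $i$. By the Nullstellensatz, such a derivation $\delta$ exists over a finite extension $E$ of $\bQ(\tau)$.

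Let $R_\fo$ be the quotient of the polynomial ring over $\fo$ by the $F_j$. Its two fibers are complete intersections with the same Hilbert function, so its graded pieces are free $\fo$-modules. Choose an $\fo$-basis, and for $f\in R_\fo\otimes E$ let $v(f)$ be the least valuation of a coefficient of $f$. Consider the minimum of $v(\delta^i(\xi)/i!)/i$ over all coordinates $\xi$ and all $i\geq 1$. After enlarging $E$ and multiplying $\delta$ by a constant, this minimum is $0$. Then the action $\exp(\lambda\delta)$, $\lambda\in\bG_a$, is defined over $\fo$ and is nontrivial on the special fiber.
\end{proof}

Two $L$-points of a proper scheme are {\it $R$-equivalent} if they are joined by a chain of images of $\bP^1_L$, with all endpoints and junctions being images of $L$-points of $\bP^1_L$.

\begin{lemma}\label{Req}
Assume that $X$ is retract rational, and let $L\supseteq\Omega_\ell$ be a field. Then any two $L$-points of $X_{(\ell)}$ at which the Jacobian matrix has rank $\rho$ are $R$-equivalent.
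\end{lemma}

\begin{proof}
The variety $X$ is retract rational over some finite extension $E$ of $\bQ(\tau)$. Choose a complete discrete valuation ring $\fo'$ dominating $\fo$ with residue field $L$. By Hensel's lemma, the two points lift to $\fo'$. The lifts are $R$-equivalent over $\Frac\fo'$, because a smooth projective retract rational variety in characteristic zero has only one $R$-equivalence class over each extension field \cite[Theorem 2.3.6]{AM11}.

It remains to recall why $R$-equivalence specializes (cf.\ \cite{Kol04}). A rational curve in the generic fiber extends to a morphism from a surface obtained from $\bP^1_{\fo'}$ by successively blowing up closed points. Each blow-up either inserts a copy of $\bP^1_L$ or leaves the set of $L$-points unchanged. By induction, all $L$-points of the special fiber of this surface are $R$-equivalent.
\end{proof}

\section{Proof of Theorem \ref{main(1)}}\label{3}

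In this section $s_1,\dots,s_5,\ep,z$ are independent variables. They will be the variables $t_1,\dots,t_7$ of the theorem. We put
\[
\pi:=\langle1,s_1\rangle\otimes\dots\otimes\langle1,s_5\rangle .
\]
This is the diagonal form in $32$ variables whose coefficients are the square-free monomials in $s=(s_1,\dots,s_5)$.

\subsection{Adjacent pairs}\label{3-1}

\begin{definition}
Two pairs $p=(p_1,p_2)$ and $p'=(p'_1,p'_2)$ in $\Qc^{\,2}$ are {\it adjacent} if the following conditions hold, where all linear combinations have coefficients in $\{0,1,-1\}$:
\begin{itemize}
\item $p'_1$ and $p'_2$ are linear combinations of $p_1$, $p_2$ and the four products $p_ip'_j$.
\item $p_1$ and $p_2$ are linear combinations of $p'_1$, $p'_2$ and the four products $p_ip'_j$.
\end{itemize}
\end{definition}

This relation is reflexive and symmetric. What matters for us is that only finitely many patterns of coefficients occur.

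\begin{lemma}\label{chain}
If $\alpha$ is a nonzero algebraic integer, then $(1/\alpha,0)$ and $(0,1)$ are joined by a chain of adjacent pairs.
\end{lemma}

\begin{proof}
Put $\beta:=1/\alpha$. For every $y\in\Qc$, the pair $(\beta,y)$ is adjacent to $(\beta,y\pm\beta)$ and to $(\beta,y+y\beta)$. Hence the set of those $y$ for which $(\beta,y)$ is joined to $(\beta,0)$ contains $0$, and it is stable under addition of $\pm\beta$ and multiplication by $1+\beta$. By Horner's rule it contains $\beta\bZ[1+\beta]=\beta\bZ[\beta]$. A monic equation for $\alpha$ shows that $1\in\beta\bZ[\beta]$. Finally, $p=(\beta,1)$ is adjacent to $p'=(0,1)$, since $p'_1=0$, $p'_2=p_2$ and $p_1=p_1p'_2$.
\end{proof}

To a pair $p$ we attach two elements of $\Qc(s,\ep)$:
\[
h_p:=\frac{\ep^2(s_1p_1^2+s_2p_2^2)}{1+s_1p_1^2+s_2p_2^2},\qquad
h^*_p:=\frac{\ep^2(s_3p_1^2+s_4p_2^2)}{1+s_3p_1^2+s_4p_2^2}.
\]
For elements $x,h,h'$ of a field containing $s_5$, we put
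\begin{align*}
P&:=(1-h')x^2+(h-h')x+s_5h'(1-h),\\
Q&:=(1-h)x^2+s_5(h-h')x+s_5h(1-h').
\end{align*}
Direct expansion gives
\begin{equation}\label{cubic}
\begin{aligned}
xP+Q&=(1-h')(x+1)(x^2+s_5h),\\
xP+h'Q&=(1-h')(x+h)(x^2+s_5h').
\end{aligned}
\end{equation}
We call a quadratic form {\it admissible} if it has the shape
\[
\theta(\xi)=\sum_i\lambda_i\xi_i^2+\ep\,\eta(\xi),
\]
where the $\lambda_i$ are distinct square-free monomials in $s$ and $\eta$ is a quadratic form with coefficients in $\bZ[s,\ep]$.

\begin{lemma}\label{forms}
There is a finite set $\Theta$ of admissible forms with the following property. Let $p,p'$ be adjacent, and let $(h,h')$ be $(h_p,h^*_{p'})$ or $(h^*_p,h_{p'})$. Let $b,b'$ be the denominators of $h,h'$ displayed above. Let $F\supseteq\Qc(s,\ep)$ be a field and let $x\in F^\times$. Then each of
\[
b,\quad b',\quad b'(1-h'),\quad b(x^2+s_5h),\quad b'(x^2+s_5h'),\quad bb'P,\quad bb'Q
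\]
is the value of a form in $\Theta$ at a nonzero vector with entries in $F$.
\end{lemma}

\begin{proof}
Exchanging $(s_1,s_2)$ with $(s_3,s_4)$, it suffices to treat $(h,h')=(h_p,h^*_{p'})$. Put $a:=s_1p_1^2+s_2p_2^2$ and $a':=s_3{p'_1}^2+s_4{p'_2}^2$, so that $b=1+a$ and $b'=1+a'$. The assertion is immediate for the first five elements, because
\[
b'(1-h')=1+a'-\ep^2a',\qquad b(x^2+s_5h)=(1+a)x^2+s_5\ep^2a,
\]
and similarly for $b'(x^2+s_5h')$. Next, since $ab'-a'b=a-a'$, we have
\begin{align}
bb'Q&=bb'x^2+s_5\ep^2ab'+\bigl[s_5\ep^2(a-a')x-\ep^2ab'x^2-s_5\ep^4aa'\bigr],\label{Q}\\
bb'P&=bb'x^2+s_5\ep^2a'b+\bigl[\ep^2(a-a')x-\ep^2a'bx^2-s_5\ep^4aa'\bigr].\label{P}
\end{align}
Consider the nonzero vector with $15$ entries
\[
\xi=\bigl(x,\ xp_i,\ xp'_j,\ xp_ip'_j;\ \ep p_i,\ \ep p_ip'_j\bigr)_{i,j=1,2}.
\]
The part of \eqref{Q} outside the bracket is the value at $\xi$ of the diagonal form with coefficients
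\[
1,\ s_i,\ s_{j+2},\ s_is_{j+2};\ s_5s_i,\ s_5s_is_{j+2}.
\]
These are distinct square-free monomials. For the terms in the bracket we have
\begin{align*}
\ep^2ax&=\ep\sum_i s_i(xp_i)(\ep p_i), &
\ep^2ab'x^2&=\ep^2\Bigl(\sum_i s_i(xp_i)^2+\sum_{i,j}s_is_{j+2}(xp_ip'_j)^2\Bigr),\\
\ep^2a'x&=\ep\sum_j s_{j+2}(xp'_j)(\ep p'_j), &
\ep^4aa'&=\ep^2\sum_{i,j}s_is_{j+2}(\ep p_ip'_j)^2.
\end{align*}
By adjacency, each $\ep p'_j$ is a combination of the last six entries of $\xi$ with coefficients in $\{0,\pm1\}$. So the bracket equals $\ep\,\eta(\xi)$, where $\eta$ has coefficients in $\bZ[s,\ep]$ and depends only on the pattern of coefficients.

For \eqref{P}, replace the entries $\ep p_i$ of $\xi$ by $\ep p'_j$ and use the second condition of adjacency. There are finitely many patterns, so finitely many forms suffice.
\end{proof}

\subsection{The ground field}\label{3-2}
For $\theta\in\Theta$, the $j$-th leading principal minor of the Gram matrix equals $\lambda_1\cdots\lambda_j\,\mu_{\theta,j}$, where
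\[
\mu_{\theta,j}\in1+\ep\,\bZ[\tfrac12][s^{\pm1},\ep].
\]
Choose $\mu_1,\dots,\mu_\kappa$ among the $\mu_{\theta,j}$ so that they form a basis of the subgroup which the $\mu_{\theta,j}$ generate in $\bQ(s,\ep)^\times$ modulo squares. Their square roots lie in $\bQ(s)((\ep))$, and $\bQ$ is algebraically closed in that field. Hence no nonempty product of distinct $\mu_i$ is a square in $\Qc(s,\ep)$. The same is then true in all sufficiently large characteristics. Fix $\ell_0>2^\kappa+2$ such that it is true in every characteristic greater than $\ell_0$.

For the rest of this section, $\Omega$ denotes an algebraically closed field of characteristic zero or greater than $\ell_0$. We put
\[
k_\Omega:=\Omega(s,\ep)(\sqrt{\mu_1},\dots,\sqrt{\mu_\kappa}),\qquad K_\Omega:=k_\Omega(z).
\]
The field $K_\Omega$ has degree $2^\kappa$ over $\Omega(s,\ep,z)$, and the products of distinct $\sqrt{\mu_i}$ form a basis. The form $\pi$ is anisotropic over $\Omega(s)$ by Lemma \ref{aniso}(3), hence over $\Omega(s)((\ep))$. Since $k_\Omega$ embeds in the latter field, $\pi$ is anisotropic over $k_\Omega$ and over $K_\Omega$.

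Let $K:=K_{\Qc}$, and let $D\subseteq K^\times$ be the group of nonzero values of $\pi$ over $K$. By Gram--Schmidt orthogonalization, each $\theta\in\Theta$ is isometric over $K$ to $\langle\lambda_1,\lambda_2,\dots\rangle$, which is a subform of $\pi$. Therefore
\begin{equation}\label{D}
\theta(\xi)\in D\quad\text{for every $\theta\in\Theta$ and every nonzero vector $\xi$ over $K$.}
\end{equation}

\subsection{A family of intersections of two quadrics}\label{3-3}
Put $h_0:=h_{(0,1)}=\ep^2s_2/(1+s_2)$. Let $Y(h)\subseteq\bP^{127}$ be defined, in four vector variables $u_1,\dots,u_4$, by
\begin{equation}\label{Y}
\begin{aligned}
(z+1)\,\pi(u_3)&=z\,\pi(u_2)+\pi(u_1),\\
(z+h_0)\,\pi(u_4)&=z\,\pi(u_2)+h\,\pi(u_1).
\end{aligned}
\end{equation}
For $\alpha\in\bP^1(\Omega)$ we set
\[
Y_\alpha:=Y\Bigl(\frac{\ep^2s_1}{\alpha^2+s_1}\Bigr),
\]
so that $Y_\infty=Y(0)$. After denominators are cleared, the equations of $Y_\alpha$ are homogeneous in the coordinates of $\alpha$. The following proposition is the heart of the article.

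\begin{prop}\label{key}
With the notation as above:
\begin{enumerate}
\item If $\alpha$ is a nonzero algebraic integer, then $Y_\alpha(K)\ne\emptyset$.
\item If $\alpha\in\bP^1(\Omega)$ and $Y_\alpha(K_\Omega)\ne\emptyset$, then $\alpha\ne\infty$ and $\alpha$ is algebraic over the prime field.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Call $h\in K$ {\it good} if there is $x\in K$ with
\[
x\in zD,\qquad x+1\in(z+1)D,\qquad x+h\in(z+h_0)D.
\]
If $h$ is good, then \eqref{Y} has a solution with $\pi(u_1)=1$ and $z\pi(u_2)=x$. The choice $x=z$ shows that $h_0$ is good.

Let $(h,h')$ be as in Lemma \ref{forms}, and suppose that $h$ is good, with witness $x$. By that lemma and \eqref{D}, the elements $1-h'$, $x^2+s_5h$, $x^2+s_5h'$, $P$ and $Q$ belong to the group $D$. Put $x':=xP/Q$. By \eqref{cubic},
\[
x'\in xD,\qquad x'+1\in(x+1)D,\qquad x'+h'\in(x+h)D.
\]
Hence $h'$ is good.

Now let $p,p'$ be adjacent. If $h_p$ is good, then $h^*_{p'}$ is good. As $p'$ is adjacent to itself, $h_{p'}$ is good as well. By Lemma \ref{chain}, the element $h_{(1/\alpha,0)}=\ep^2s_1/(\alpha^2+s_1)$ is good.

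(2) Since $\pi$ is anisotropic over $k_\Omega$, its nonzero values over $k_\Omega(z)$ have even order at $z=0$ and at $z=-1$. For $h=0$, the second equation of \eqref{Y} therefore forces $u_2=u_4=0$, and then the first forces $u_1=u_3=0$. So $Y_\infty(K_\Omega)=\emptyset$ for every $\Omega$.

Suppose that $\alpha$ is transcendental over the prime field and that $Y_\alpha$ has a $K_\Omega$-point. Choose a valuation $v$ of $\Omega$, trivial on the prime field, with $v(\alpha)<0$. Its residue field $\Omega'$ is algebraically closed and has the same characteristic. After clearing denominators, the coordinates of the point are $\Omega$-linear combinations of monomials in $s,\ep,z$ times basis elements of $K_\Omega$. Scale them so that the least valuation of a coefficient is $0$, and reduce. This gives a point of $Y_\infty(K_{\Omega'})$, a contradiction.
\end{proof}

\subsection{From algebraic integers to algebraic numbers}\label{3-4}
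Let $C\subseteq\bP^2$ be the Fermat curve of degree $2^\kappa+2$, and let $\alpha:C\to\bP^1$ be the morphism given by two of its coordinates.

\begin{lemma}\label{const}
We have $C(K_\Omega)=C(\Omega)$.
\end{lemma}

\begin{proof}
The curve $C$ is smooth over $\Omega$ and has canonical sheaf $\mathcal{O}_C(2^\kappa-1)$. Every effective divisor of degree $2^\kappa$ imposes independent conditions on this sheaf, so by Riemann--Roch no such divisor moves in a pencil. Thus $\mathrm{Sym}^{2^\kappa}C$ injects into the Jacobian. The sum of the Galois conjugates of a point of $C(K_\Omega)$ defines a rational map $\bA^7\dashrightarrow\mathrm{Sym}^{2^\kappa}C$, which must be constant. Hence the point is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main(1)}]
Let $V_\tau\subseteq(C\times\bP^{127})^4$ be the closed subscheme of points $(c_i,y_i)_{1\le i\le4}$ such that, with $\alpha_i:=\alpha(c_i)$,
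\begin{equation}\label{V}
y_i\in Y_{\alpha_i}\quad(1\le i\le4),\qquad \alpha_1\alpha_4-\alpha_2\alpha_3=1,\qquad \alpha_1=\tau\alpha_2 .
\end{equation}
The last two equations are understood in multihomogeneous form.

Let $\tau\in\Qc^\times$. Every finitely generated ideal of the ring of all algebraic integers is principal. So there are algebraic integers $\alpha_1,\dots,\alpha_4$ satisfying the last two equations. Necessarily $\alpha_1\alpha_2\ne0$, and adding an integer multiple of $(\alpha_1,\alpha_2)$ to $(\alpha_3,\alpha_4)$ makes all four nonzero. By Proposition \ref{key}(1), $V_\tau(K)\ne\emptyset$. For $\tau=0$, take $(\alpha_1,\dots,\alpha_4)=(0,1,-1,1)$; we return to this value at the end of the proof.

Conversely, suppose that $\tau\in\Omega$ and $V_\tau(K_\Omega)\ne\emptyset$. By Lemma \ref{const} and Proposition \ref{key}(2), each $\alpha_i$ is an element of $\Omega$ which is algebraic over the prime field. By \eqref{V}, $\alpha_2\ne0$, and $\tau=\alpha_1/\alpha_2$ is algebraic.

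After a Segre--Veronese embedding of large degree, $V_\tau$ is cut out by quadratic forms. Expand the unknowns and the equations in the basis of $K_\Omega$ over $\Omega(s,\ep,z)$, and clear the powers of $2$ and of the $s_i$ from the denominators. We obtain quadratic forms with coefficients in $\bZ[\tau,s,\ep,z]$, independent of $\Omega$, which have a nontrivial common zero over $\Omega(s,\ep,z)$ if and only if $V_\tau(K_\Omega)\ne\emptyset$. They satisfy (2), and they satisfy (1) for $\tau\neq0$. Proposition \ref{key}(1) does not cover $\alpha_1=0$, but multiplying all the forms by $\tau$ gives (1) for $\tau=0$ and changes nothing for $\tau\ne0$.
\end{proof}

\section{Proof of Theorem \ref{main(2)}}\label{4}

\subsection{Construction of the family}\label{4-1}
Let $Q_1,\dots,Q_r$, $N$ and $\ell_0$ be as in Theorem \ref{main(1)}, and put $\rho:=2(r+3)$. For a positive integer $e$, let $d$ be the least odd integer such that $d\ge e+11$ and $d\ge e+\deg_tQ_j$ for all $j$. Put
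\[
n:=e+9+\rho d+\rho,\qquad \nu:=n+N(\rho+1),\qquad m:=N(\rho+1)+\rho+\nu .
\]
These numbers grow linearly in $e$, so we can fix $e$ with $2^e\ge\nu+\rho$. We use the homogeneous coordinates
\begin{align*}
&t_0,\dots,t_7;\quad a_1,\dots,a_e;\quad c_1,c_2;\quad b_1,\dots,b_{\rho d};\quad \sigma_1,\dots,\sigma_\rho &&\text{on }\bP^n,\\
&u_1,\dots,u_{\rho+1};\quad x;\quad y_1,\dots,y_\rho;\quad w_1,\dots,w_\nu &&\text{on }\bP^m,
\end{align*}
where each $u_i$ is a vector of $N$ coordinates. All forms below have bidegree $(d,2)$. We write them with $t_0=1$; they are to be homogenized by powers of $t_0$.

List the square-free monomials in $a_1,\dots,a_e$ as $m_1=1,m_2,\dots,m_{2^e}$. For a tuple $v$ of at most $2^e$ variables, put $\Pi(v):=\sum_im_iv_i^2$. Define
\[
q_j:=\sum_{i=1}^{\rho+1}m_iQ_j(u_i)\quad(1\le j\le r),\qquad q_{r+1}=q_{r+2}=q_{r+3}:=0,
\]
and $q_{j+r+3}:=q_j$ for $1\le j\le r+3$. Our family is given by the equations
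\[
F_j:=q_j+G_j=0\qquad(1\le j\le\rho),
\]
where the $G_j$ are forms with integer coefficients lying in the ideal $I$ generated by $x$, the $y_i$ and the $w_i$.

We prescribe the $G_j$ modulo two distinct primes $\ell_1,\ell_2>\max(\ell_0,d)$. Put
\begin{align*}
f_j&:=q_j+x^2\quad(1\le j\le r), & f_{r+1}&:=t_1\cdots t_7\,a_1\cdots a_e\,c_1c_2\,x^2,\\
f_{r+2}&:=\Pi(b)\,x^2, & f_{r+3}&:=\Pi(w),
\end{align*}
and $f_{j+r+3}:=f_j$ for $1\le j\le r+3$. The first requirement is
\begin{equation}\label{mod1}
F_j\equiv f_j-\sigma_j^dy_j^2\pmod{\ell_1}\qquad(1\le j\le\rho).
\end{equation}
Put $g:=c_1^d-c_2^d+1+\sum_{i=1}^7t_i^d+\sum_{i=1}^ea_i^d$. The second requirement is that, modulo $\ell_2$,
\begin{equation}\label{mod2}
\begin{gathered}
F_{r+1}\equiv g\,x^2,\qquad F_{r+2}\equiv(\Pi(b,\sigma)-1)\,x^2,\qquad F_{r+3}\equiv\Pi(w,y)-x^2,\\
F_j\equiv q_j-xy_j\quad\text{for all other } j.
\end{gathered}
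\end{equation}
Both requirements are compatible with $G_j\in I$.

\begin{lemma}\label{smooth}
The $G_j$ can be chosen so that \eqref{mod1} and \eqref{mod2} hold and the $F_j$ define a smooth variety of codimension $\rho$ over $\bQ(\tau)$.
\end{lemma}

\begin{proof}
The integer points in a congruence class modulo $\ell_1\ell_2$ are Zariski dense in the space of coefficients. So it suffices to prove smoothness for general $G_j\in I$.

Let $\Sigma\subseteq\bP^n\times\bP^m$ be the zero locus of $I$. The forms of bidegree $(d,2)$ in $I$ have no base point outside $\Sigma$, so generic smoothness gives the assertion there. Along $\Sigma$, the derivatives of the $F_j$ with respect to $x,y,w$ form a $\rho\times(1+\rho+\nu)$ matrix of general forms of bidegree $(d,1)$. Its rank drops in codimension $\nu+2$. Since $\dim\Sigma=\nu-1$, it has rank $\rho$ everywhere on $\Sigma$.
\end{proof}

Fix such $G_j$. Let $T\subseteq\bA^1_\bQ$ be a nonempty open subset over which the $F_j$ define a smooth family $\cX\to T$ of codimension $\rho$. Each complex fiber $X_\tau$ has Picard rank two, and its anticanonical class has bidegree $(n+1-\rho d,\ m+1-2\rho)$, which is ample. The projection $X_\tau\to\bP^n$ is thus a Mori fiber space. Its generic fiber is a smooth complete intersection of $\rho$ quadrics.

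The implications $(2)\Rightarrow(3)$ and $(4)\Rightarrow(5)$ in Theorem \ref{main(2)} are trivial. So the theorem is a consequence of the following proposition:

\begin{prop}\label{prop}
Let $\tau\in T(\bC)$. Then:
\begin{enumerate}
\item If $\tau$ is algebraic, then $X_\tau$ is rational and contains a vertical cylinder.
\item If $\tau$ is transcendental, then $X_\tau$ contains no cylinder.
\item If $\tau$ is transcendental, then $X_\tau$ is not retract rational.
\end{enumerate}
\end{prop}

\subsection{Case of algebraic parameters}\label{4-2}

\begin{proof}[Proof of Proposition \ref{prop}(1)]
By Theorem \ref{main(1)}(1), the $Q_j$ have a nontrivial common zero $v$ over $F:=\bC(\bP^n)$. The conditions $x=0$, $y=0$, $w=0$ and $u_1,\dots,u_{\rho+1}\in Fv$ define a $\rho$-dimensional linear subspace of $\bP^m_F$ on which all $q_j$ and $G_j$ vanish. By Lemma \ref{linear}, the generic fiber of $X_\tau\to\bP^n$ is $F$-rational and contains a cylinder. Hence $X_\tau$ is rational, and the cylinder spreads out to a vertical one.
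\end{proof}

\subsection{Case of transcendental parameters}\label{4-3}
Let $\tau$ be transcendental. We use the notation of \S\ref{2-2} for $X=X_\tau$. For $\ell\in\{\ell_1,\ell_2\}$, Theorem \ref{main(1)}(2) and Lemma \ref{aniso}(3) give:
\begin{equation}\label{an}
\text{$\Pi$ and the system $q_1,\dots,q_r$ are anisotropic over $\Omega_\ell(t_1,\dots,t_7,a_1,\dots,a_e)$.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop}(2)]
Let $R:=R_{\ell_1}$, and let $A$ be the polynomial ring over $\Omega_{\ell_1}$ in all the homogeneous coordinates other than the $\sigma_j$ and $y_j$. By \eqref{mod1}, $R$ is the tensor product over $A$ of the free $A$-modules $A[\sigma_j,y_j]/(\sigma_j^dy_j^2-f_j)$. Since $d$ is odd and $f_j\ne0$, each curve $\sigma_j^dy_j^2=f_j$ is isomorphic to $\bG_m$ over $\Frac A$. Hence $R$ is a domain of dimension $n+m+2-\rho$, and $\Frac R$ is purely transcendental over $\Frac A$. By Lemma \ref{Ga}, it suffices to prove that every $\bG_a$-action on $\Spec R$ is trivial. Let $\varphi:R\to R[\lambda]$ be the coaction.

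\begin{claim}
Each $f_j$ is invariant.
\end{claim}

Indeed, let $j\le r+3$ and $j':=j+r+3$. The difference of the equations indexed by $j$ and $j'$ is $\sigma_{j'}^dy_{j'}^2-\sigma_j^dy_j^2$. At a point of $\Spec R$ where $f_j=0$, we have $\sigma_jy_j=\sigma_{j'}y_{j'}=0$, so the differential of this difference vanishes. Thus the divisor $\{f_j=0\}$ lies in the singular locus. As $R$ is a domain, this divisor is a union of irreducible components of the singular locus. It is therefore stable under the connected group $\bG_a$. On every orbit outside it, $f_j$ pulls back to a nowhere vanishing function on $\bA^1$, which is constant. This proves the claim.

Since $R$ is a domain, every factor of a nonzero invariant is invariant. From $f_j=\sigma_j^dy_j^2$ we see that all $\sigma_j$ and $y_j$ are invariant. From $f_{r+1}$, whose homogenization is divisible by $t_0$, we see that $x$ and all $t_i$, $a_i$, $c_i$ are invariant. It follows that $\Pi(b)$, $\Pi(w)$ and $q_1,\dots,q_r$ are invariant.

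By \eqref{an} and Lemma \ref{aniso}(1), $\Pi$ and the system $q_1,\dots,q_r$ are anisotropic over $\Frac R$. By Lemma \ref{aniso}(2), the polynomial vectors $\varphi(b)$, $\varphi(w)$ and $\varphi(u)$ are regular at $\lambda=\infty$, so they do not depend on $\lambda$. Thus all coordinates are invariant, and the action is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}(3)]
Write $\Omega:=\Omega_{\ell_2}$. Let $S\subseteq\bP^{e+9}_\Omega$ be the hypersurface $g=0$ in the coordinates $t,a,c$. It is smooth, and its canonical sheaf $\mathcal{O}_S(d-e-10)$ is very ample. Put $L:=\Omega(S)$, and let $\xi\in S(L)$ be the generic point.

Every morphism $\gamma:\bP^1_L\to S_L$ with $\gamma(0)=\xi$ is constant. To see this, spread $\gamma$ out to a morphism $S^\circ\times\bP^1\to S$, where $S^\circ\subseteq S$ is open and the restriction to $S^\circ\times\{0\}$ is the inclusion. Every regular differential form on $S^\circ\times\bP^1$ is pulled back from $S^\circ$. Hence $\gamma^*\omega=\mathrm{pr}_1^*\omega$ for each regular canonical form $\omega$ on $S$. The ratios of such forms generate $L$, so $\gamma=\mathrm{pr}_1$.

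The field $L$ is the function field of a smooth plane curve over $\Omega(t_1,\dots,t_7,a_1,\dots,a_e)$, and this curve has the rational point $c_1=c_2$ on the line at infinity. By \eqref{an} and Lemma \ref{aniso}(1), $\Pi$ and the system $q_1,\dots,q_r$, with their coefficients evaluated at $\xi$, are anisotropic over $L$.

By \eqref{mod2}, the affine chart $t_0=x=1$ of $X_{(\ell_2)}$ is given by
\begin{equation}\label{chart}
g=0,\qquad \Pi(b,\sigma)=1,\qquad \Pi(w,y)=1,\qquad q_j=y_j\quad(j\ne r+1,r+2,r+3).
\end{equation}
Let $\mathcal{S}$ be the set of $L$-points of this chart whose image in $S$ is $\xi$.

\begin{claim}
$\mathcal{S}$ is a union of $R$-equivalence classes of $X_{(\ell_2)}(L)$.
\end{claim}

Indeed, let $\gamma:\bP^1_L\to X_{(\ell_2)}$ send some $L$-point into $\mathcal{S}$. The coordinates of $\gamma$ in the chart are rational functions satisfying \eqref{chart}. The induced map to $S$ passes through $\xi$, so the coordinates $t,a,c$ are constant. Consider any $L$-point of $\bP^1$. By Lemma \ref{aniso}(2), the second and third equations of \eqref{chart} show that $b,\sigma,w,y$ are regular there. The last equations then show that $u$ is regular there too. Hence $\gamma(\bP^1(L))\subseteq\mathcal{S}$, which proves the claim.

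Over any point of $S$ with $t_0c_1\ne0$, consider the point of the chart with $b_1=w_1=1$ and with all other coordinates among $b,\sigma,u,y,w$ equal to zero. The Jacobian matrix of \eqref{chart} has rank $\rho$ at this point, as one sees by differentiating with respect to $c_1$, $b_1$, $w_1$ and the $y_j$. Applying this to $\xi$ and to an $\Omega$-point of $S$, we obtain two such $L$-points, exactly one of which lies in $\mathcal{S}$. By the claim they are not $R$-equivalent. By Lemma \ref{Req}, $X_\tau$ is not retract rational.
\end{proof}

\begin{remark}
The dimension of $X_\tau$ is very large, and we have made no attempt to reduce it. The construction says nothing about Problem \ref{prob} for threefolds or for cubic fourfolds. We also do not know whether $X_\tau$ is birationally ruled when $\tau$ is transcendental.
\end{remark}

\end{document}
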